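# Soliton resolution for the energy-critical heat equation without a boundedness assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Soliton resolution for the energy-critical heat equation is known for solutions that are bounded in $\dot H^1$. We remove this assumption in every dimension $D\ge3$, without symmetry or sign conditions. We first show that, along the flow, the energy controls the $\dot H^1$ norm. We then show that every finite-time blow-up solution resolves, in the parabolic region around each point, into solitons on top of a spatially constant solution. As an application, every radial blow-up in dimensions $D\ge7$ is of Type I.

## 1. Introduction

Let $D\ge3$ and set
$$a=\tfrac{D-2}{2},\quad p=\tfrac{D+2}{D-2},\quad \alpha=\tfrac1{p-1}=\tfrac a2,\quad \kappa=\alpha^\alpha,\quad f(z)=|z|^{p-1}z .$$
Throughout, $u\in C([0,T);\dot H^1(\mathbb R^D))$ is the maximal solution of
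$$u_t=\Delta u+f(u),\qquad u(0)=u_0 .$$
It is bounded and classical on compact subintervals of $(0,T)$; see [3, 4]. Its energy satisfies
$$E(u)=\int\tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1},\qquad E(u(t))+\int_0^t\|u_t\|_2^2=E(u_0).$$
If $T<\infty$, the blow-up is of *Type I* if $\limsup_{t\to T}(T-t)^\alpha\|u(t)\|_\infty<\infty$, and of *Type II* otherwise.

A *soliton* is a nonzero solution $Q\in\dot H^1$ of $\Delta Q+f(Q)=0$. Write $Q_{\lambda,x}=\lambda^{-a}Q((\cdot-x)/\lambda)$ and $Q_\lambda=Q_{\lambda,0}$. The radial solitons are $\pm W_\lambda$, where
$$W(x)=(D(D-2))^{a/2}(1+|x|^2)^{-a}.$$
We say that a family $v(t)$ *resolves* if every sequence of times tending to the final time has a subsequence along which
$$v(t_n)=\sum_{j=1}^N Q^j_{\lambda_n^j,x_n^j}+o_{\dot H^1}(1),\qquad \frac{\lambda_n^j}{\lambda_n^k}+\frac{\lambda_n^k}{\lambda_n^j}+\frac{|x_n^j-x_n^k|}{\lambda_n^j}\to\infty\quad(j\ne k),$$
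for some $N\ge0$ and solitons $Q^j$.

### Previous results

**Theorem A** (Aryan; [1] for radial solutions, [2] in general). *Assume*
$$\sup_{t<T}\|\nabla u(t)\|_2<\infty. \tag{H}$$
*Then $u(t)-u^*$ resolves for some $u^*\in\dot H^1$, with $u^*=0$ if $T=\infty$. The scales are $o(\sqrt t)$ if $T=\infty$ and $o(\sqrt{T-t})$ otherwise. If $u$ is radial, then*
$$u(t)=u^*+\sum_{j=1}^N\iota_jW_{\lambda_j(t)}+o_{\dot H^1}(1)$$
*with fixed $N$, fixed signs $\iota_j$ and continuous scales $\lambda_1\ll\dots\ll\lambda_N$.*

The later radial classification results also assume (H). Under (H), radial solutions are global and their bubble towers are classified for $D\ge7$ (K. Kim and Merle [13]) and for $D=6$ (Jeong and T. Kim [12]). For $D\le5$ there is at most one bubble (T. Kim [14]).

Ishiwata [10] obtained (H) for global solutions by a compactness argument. In finite time (H) can fail. It fails for every Type I solution [16], and also for Harada's radial Type II solution in dimension six [8].

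Without (H), blow-up is known to be of Type I in the following cases:

- nonnegative radial solutions (Matano and Merle [15]);
- solutions near $W$ when $D\ge7$ (Collot, Merle and Raphaël [4]);
- nonnegative solutions when $D\ge7$ (Wang and Wei [17], who also study tangent flows and energy concentration).

The formal analysis in [5] finds sign-changing Type II blow-up for $3\le D\le6$.

### New results

Put $\mathbf e=|\nabla u|^2+|u|^{p+1}$.

**Theorem 1.** *If $\|\nabla u_0\|_2\le R$, there is $C=C(D,R)$ such that, for $0\le t<T$:*

(a) $\displaystyle\int_{\mathbb R^D}\mathbf e(t)\le C\big(1+|E(u(t))|\big)$;

(b) $\displaystyle\int_{B(x,r)}\mathbf e(t)\le C$ *for all $x$ and all $r>0$ with $t+r^2\le T$.*

Thus (H) holds if and only if the energy is bounded below. Letting $r\to\infty$ in (b) bounds every global solution in terms of $\|\nabla u_0\|_2$ alone. This is a uniform version of Ishiwata's result, and it makes Theorem A applicable to all global solutions.

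The next theorem covers all other solutions. For $x_0\in\mathbb R^D$ and a finite $t_0\in(0,T]$, the similarity variables centred at $(t_0,x_0)$ are
$$w(s,y)=(t_0-t)^\alpha u\big(t,x_0+\sqrt{t_0-t}\,y\big),\qquad s=-\log(t_0-t).$$
Fix a smooth radial cutoff $0\le\chi\le1$, supported in $B(0,1)$ and equal to $1$ on $B(0,\frac12)$.

**Theorem 2.** *Let $T<\infty$.*

(a) *Let $x_0\in\mathbb R^D$, and centre $w$ at $(T,x_0)$. There is $b=b(x_0)\in\{0,\pm\kappa\}$ such that $w(s)\to b$ in $H^1_{\rm loc}(\mathbb R^D\setminus\{0\})$. Moreover, $v(s)=\chi\,(w(s)-b)$ resolves as $s\to\infty$, with all scales and centres tending to $0$. If $u$ is radial and $x_0=0$, then*
$$v(s)=\sum_{j=1}^N\iota_jW_{\mu_j(s)}+o_{\dot H^1}(1)\tag{1.1}$$
*with fixed $N\ge0$, fixed signs and continuous scales $\mu_1\ll\dots\ll\mu_N\ll1$.*

(b) *Condition* (H) *holds if and only if $b(x_0)=0$ for every $x_0$.*

In the original variables, (1.1) reads
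$$u(t)=b\,(T-t)^{-\alpha}+\sum_{j=1}^N\iota_jW_{\lambda_j(t)}+g(t),\qquad \lambda_1\ll\dots\ll\lambda_N\ll\sqrt{T-t},$$
where $\int_{|x|<L\sqrt{T-t}}(|\nabla g|^2+|g|^{p+1})\to0$ for every $L$.

**Theorem 3.** *Let $u$ be radial, of arbitrary sign, with Type II blow-up. Then $N\ge1$ in (1.1), and $D\le6$. If $D\le5$, then $b(0)=0$.*

Dimension six is a true exception: the solution in [8] is a bubble on a nonzero background.

**Corollary 4.** *Let $u_0\in\dot H^1$ be radial.*

1. *If $D\ge7$, then either $u$ has Type I blow-up, or $u$ is global and satisfies* (H), *so that Theorem A and the classification in* [13] *apply.*
2. *If $D\le5$ and $u$ blows up in finite time at the origin only, then either the blow-up is of Type I, or* (H) *holds, so that Theorem A and* [14] *apply.*

The corollary follows at once, since $b=0$ at points near which $u$ stays bounded. As in [2], the nonradial solitons in Theorem 2 may depend on the subsequence. The proofs of Theorems 1–3 do not use Theorem A. The main new tool is Proposition 5.

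## 2. Preliminaries

Write $P_\tau=e^{\tau\Delta}$ and $\Lambda=y\cdot\nabla+a$. Put $[h]=\int h\rho$, where $\rho=(4\pi)^{-D/2}e^{-|y|^2/4}$.

**The Giga–Kohn estimates** [7]. For any centre $(t_0,x_0)$,
$$w_s+\tfrac12\Lambda w=\Delta w+f(w).\tag{2.1}$$
The energy $\mathcal E(w)=[\frac12|\nabla w|^2+\frac\alpha2w^2-\frac1{p+1}|w|^{p+1}]$ satisfies
$$\frac{d\mathcal E}{ds}=-[w_s^2],\qquad [ww_s]=-2\mathcal E+\tfrac2D[|w|^{p+1}].$$
At $t=0$ we have $\mathcal E\le C(D,R)$, by Sobolev's inequality and scale invariance. If $[w^2]^{(p+1)/2}>D\mathcal E$ at some time, Jensen's inequality would force $[w^2]$ to blow up at a finite $s$. Therefore, with $C=C(D,R)$,
$$[w^2]^{\frac{p+1}2}\le D\mathcal E\le C,\qquad \int[w_s^2]\,ds\le C,\qquad [|\nabla w|^2+|w|^{p+1}]\le C+C[w_s^2]^{1/2}.\tag{2.2}$$
Since $[|w|^{p+1}]=\tau^{1+2\alpha}P_\tau|u(t_0-\tau)|^{p+1}(x_0)$ with $\tau=e^{-s}$, it follows that
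$$\int_{\sigma/2}^{\sigma}\big(P_\tau|u(t_0-\tau)|^{p+1}(x_0)\big)^2d\tau\le C\sigma^{-1-4\alpha}\qquad(0<\sigma\le t_0).\tag{2.3}$$

**Persistence of large values.** Interior parabolic estimates and scaling give $c_*=c_*(D)\in(0,1)$ with the following property. If $|u(t_0,x_0)|=\lambda^{-a}$ and $|u|\le(2/\lambda)^a$ on $[t_0-\lambda^2,t_0]\times B(x_0,\lambda)$, then
$$|u|\ge\tfrac12\lambda^{-a}\quad\text{on }[t_0-c_*^2\lambda^2,t_0]\times B(x_0,c_*\lambda).\tag{2.4}$$

**Profile decomposition** (Gérard [6]). Let $v_n$ be bounded in $\dot H^1$. Along a subsequence there are parameters $(\lambda_n^j,x_n^j)$, pairwise orthogonal as in Section 1, and weak limits $\psi^j$ of $(\lambda_n^j)^av_n(x_n^j+\lambda_n^j\,\cdot)$, such that for every $J$
$$\|\nabla v_n\|_2^2=\sum_{j\le J}\|\nabla\psi^j\|_2^2+\|\nabla r_n^J\|_2^2+o(1),\qquad \|v_n\|_{p+1}^{p+1}\to\sum_j\|\psi^j\|_{p+1}^{p+1}.\tag{2.5}$$
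Here $r_n^J=v_n-\sum_{j\le J}\psi^j_{\lambda_n^j,x_n^j}$.

We also use the bound $|h(r)|\le Cr^{-a}\|\nabla h\|_2$ for radial $h\in\dot H^1$.

## 3. Proof of Theorem 1

A soliton satisfies $\int|Q|^{p+1}=\int|\nabla Q|^2$. We show that one half of this identity holds for $u(t)$ at every time, up to errors controlled by the dissipation and by the solution at an earlier time.

**Proposition 5.** *For each $\varepsilon>0$ there are $c\in(0,1]$ and $C$, depending only on $D,R,\varepsilon$, with the following property. Let $\omega(x)=e^{-\gamma|x-x_0|}$ with $\gamma\ge0$. If $0\le t'<t<T$ and $\gamma^2(t-t')\le c$, then*
$$\int|u(t)|^{p+1}\omega\le(1+\varepsilon)\int|\nabla u(t)|^2\omega+C\int_{t'}^t\!\!\int u_t^2\,\omega+C\int|u(t')|^{p+1}\omega .$$

*Proof.* By continuity we may assume $t'>0$. Put $\tau_0=(t-t')/2$ and $\vartheta=\gamma\sqrt{\tau_0}\le1$. For $0<\tau\le\tau_0$ let
$$g=u(t),\qquad h(\tau)=u(t-2\tau)-g,\qquad \Psi(\tau)=P_\tau f(u(t-2\tau)).$$
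Let $\|\cdot\|_\omega$ be the norm of $L^2(\omega\,dx)$, and let $\iint$ denote integration over $(0,\tau_0)\times\mathbb R^D$. Set
$$A=\int|g|^{p+1}\omega,\quad A_0=\int|u(t')|^{p+1}\omega,\quad \delta=\int_{t'}^t\|u_t\|_\omega^2,\quad S=2\iint\Psi^2\omega .$$

We have $|\omega(y)-\omega(x)|\le\gamma|x-y|e^{\gamma|x-y|}\omega(x)$. Hence, for $\tau\le2\tau_0$, the operators $P_\tau$ and $\tau\Delta P_\tau$ are uniformly bounded on $L^2(\omega\,dx)$ and $L^{p+1}(\omega\,dx)$, and
$$|P_\tau(\omega F)-\omega P_\tau F|\le C\vartheta\,\omega\|F\|_\infty .\tag{3.1}$$
On nonnegative functions, $P_\tau\le2^{D/2}P_{\tau'}$ whenever $\tau\le\tau'\le2\tau$.

*Step 1: the size of $S$.* By the equation,
$$\Psi=-\Delta P_\tau g-\Delta P_\tau h+P_\tau u_t(t-2\tau).$$
Hardy's inequality in $\tau$ gives $\iint\tau^{-2}h^2\omega\le C\delta$. So the last two terms have norm at most $C\sqrt\delta$ in $L^2(\omega\,dx\,d\tau)$. For $z=P_\tau g$,
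$$\frac d{d\tau}\|\nabla z\|_\omega^2\le-2\|\Delta z\|_\omega^2+2\gamma\|\Delta z\|_\omega\|\nabla z\|_\omega\le-(2-\vartheta)\|\Delta z\|_\omega^2+\frac{C\vartheta}{\tau_0}\|\nabla g\|_\omega^2 .$$
Integrating in $\tau$, we obtain
$$\sqrt S\le(1+C\vartheta)\|\nabla g\|_\omega+C\sqrt\delta .\tag{3.2}$$

*Step 2: splitting Duhamel's formula.* Let $\tau_j=2^{-j}\tau_0$ and $I_j=(\tau_j/2,\tau_j]$ for $j\ge0$. Define
$$M(\tau,x)=\tau^{-1-\alpha}+\tau^\alpha P_{2\tau}|u(t-2\tau)|^{p+1}(x).$$
The inequality $|z|^p\le\tau^{-1-\alpha}+\tau^\alpha|z|^{p+1}$ and (2.3) with $t_0=t$ give, for every $x$,
$$P_\tau|\Psi|\le M,\qquad \|M(\cdot,x)\|_{L^2(I_j)}\le C\tau_j^{-\frac12-\alpha},\qquad \int_\sigma^{\tau_0}M\,d\tau\le C\sigma^{-\alpha}.\tag{3.3}$$

Fix $\eta>0$. For $\tau\in I_j$, put $\Psi_1(\tau,x)=\Psi(\tau,x)$ if $\|\Psi(\cdot,x)\|_{L^2(I_j)}>\eta\tau_j^{-1/2-\alpha}$, and $\Psi_1(\tau,x)=0$ otherwise. Let $\Psi_2=\Psi-\Psi_1$. Cauchy–Schwarz on each $I_j$ yields
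$$\iint|\Psi_1|M\omega\le C\eta^{-1}S,\qquad \int_{I_j}|\Psi_2|\,d\tau\le\eta\tau_j^{-\alpha}.\tag{3.4}$$
By Duhamel's formula, $g=g_0+g_1+g_2$, where
$$g_0=P_{2\tau_0}u(t'),\qquad g_i=2\int_0^{\tau_0}P_\tau\Psi_i(\tau)\,d\tau\quad(i=1,2).$$
The first piece satisfies $\int|g_0|^{p+1}\omega\le CA_0$.

*Step 3: $g_2$ is small.* We use Hedberg's device [9]. Let $\Gamma^2=\int_0^{\tau_0}|P_\tau\Psi_2|^2d\tau$, so that $\int\Gamma^2\omega\le CS$. By (3.4),
$$\int_{I_j}P_\tau|\Psi_2|\,d\tau\le CP_{\tau_j}\int_{I_j}|\Psi_2|\,d\tau\le C\eta\tau_j^{-\alpha}.$$
Hence $|g_2|\le C\eta\sigma^{-\alpha}+2\sigma^{1/2}\Gamma$ for all $\sigma>0$. Optimizing in $\sigma$ at each point gives $|g_2|^{p+1}\le C\eta^{p-1}\Gamma^2$. Therefore
$$\int|g_2|^{p+1}\omega\le C\eta^{p-1}S.$$

*Step 4: the main term.* We have $\int f(g)g_1\omega=2\iint\Psi_1P_\tau(\omega f(g))$. Fix $K\ge1$, and put $k=K\tau^{-\alpha}$ and $f_k(z)=f(\max(-k,\min(z,k)))$. Then
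$$|f_k|\le K^p\tau^{-1-\alpha},\qquad \operatorname{Lip}f_k\le pK^{p-1}\tau^{-1},\qquad |(f-f_k)(z)|\le|z|^p1_{|z|>k}\le|z|^{p+1}/k .$$
Decompose
$$\begin{aligned}P_\tau(\omega f(g))={}&\omega\Psi+\omega P_\tau\big((f_k-f)(g+h)\big)+\omega P_\tau\big(f_k(g)-f_k(g+h)\big)\\&+\big(P_\tau(\omega f_k(g))-\omega P_\tau f_k(g)\big)+P_\tau\big(\omega\,(f-f_k)(g)\big),\end{aligned}$$
and integrate each term against $2\Psi_1$.

- The first term contributes at most $S$.
- The second is bounded by $CK^{-1}M\omega$. By (3.4) it contributes at most $CS/(K\eta)$.
- The third is bounded by $CK^{p-1}\omega P_\tau(|h|/\tau)$. It contributes at most $CK^{p-1}\sqrt{S\delta}$.
- The fourth is bounded by $C\vartheta K^pM\omega$, by (3.1). It contributes at most $C\vartheta K^pS/\eta$.
- By the symmetry of $P_\tau$ and (3.3), the fifth contributes at most
$$2\int\omega|g|^p\int_{\{\tau<\tau_0:\ \tau^{-\alpha}<|g|/K\}}M\,d\tau\,dx\le CA/K.$$

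Since $A=\int f(g)(g_0+g_1+g_2)\omega$, Hölder's inequality gives
$$A\le S+CA^{\frac p{p+1}}(A_0+\eta^{p-1}S)^{\frac1{p+1}}+\frac{CA}K+\frac C\eta\Big(\frac1K+\vartheta K^p\Big)S+CK^{p-1}\sqrt{S\delta},$$
with $C=C(D,R)$. Given $\varepsilon'>0$, apply Young's inequality. Choose $\eta$ small, then $K$ large, then $c$ small, which makes $\vartheta$ small. We obtain $A\le(1+\varepsilon')S+C_{\varepsilon'}(\delta+A_0)$, and (3.2) completes the proof. ∎

*Proof of Theorem 1.* Fix $\varepsilon$ with $1+\varepsilon<\frac{p+1}2$, and let $E_\omega$ be the energy with weight $\omega$. Substituting $\|\nabla u\|_\omega^2=2E_\omega+\frac2{p+1}A$ into Proposition 5 gives
$$\int\mathbf e(t)\,\omega\le C\big(\max(E_\omega(u(t)),0)+\delta+A_0\big).\tag{3.5}$$
Part (a) is the case $\omega=1$, $t'=0$, in which $\delta=E(u_0)-E(u(t))$.

For (b), rescale so that $r=1$. We may assume $t>0$. Take $\gamma=1$ and $t_1=\max(0,t-c)$. Applying (2.2) with centre $(t+1,x)$ gives
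$$\int_{t_1}^t\int_{B(x,1)}(\mathbf e+u_t^2)\le C\quad\text{for all }x,\qquad\text{hence}\qquad\int_{t_1}^t\!\int(\mathbf e+u_t^2)\,\omega\le C.$$
There is $t'\in[t_1,t)$ with $\int\mathbf e(t')\omega\le C$: take $t'=0$ if $t\le c$, and average in time otherwise. Finally,
$$\frac{d}{dt}E_\omega=-\int u_t^2\omega-\int u_t\nabla u\cdot\nabla\omega\le\tfrac14\|\nabla u\|_\omega^2 .$$
So all three terms on the right of (3.5) are bounded. ∎

## 4. Proof of Theorem 2(a)

By Theorem 1(b), $w(s)$ is bounded in $H^1(B(y,1))$, uniformly in $s$ and $y$. Put $\mathcal N(h)=\|\nabla h\|_2^2-\|h\|_{p+1}^{p+1}$.

**Step 1: the background.** We use the Pohozaev multiplier of Giga and Kohn. Let $G=\frac{|w|^{p+1}}{p+1}-\frac\alpha2w^2$. Integration by parts in (2.1) gives
$$\begin{aligned}
[w_s\,y\cdot\nabla w]&=-[|\nabla w|^2]+[(D-\tfrac12|y|^2)(\tfrac12|\nabla w|^2-G)],\\
[w_sw]&=[|w|^{p+1}-|\nabla w|^2-\alpha w^2],\\
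[w_s|y|^2w]&=[|y|^2(|w|^{p+1}-|\nabla w|^2-\alpha w^2)]+[(D-\tfrac12|y|^2)w^2].
\end{aligned}$$
Adding these with coefficients $1$, $a$ and $-\frac1{2(p+1)}$ yields
$$[|y|^2|\nabla w|^2]=-2D\Big[w_s\Big(\Lambda w-\frac{|y|^2w}{2(p+1)}\Big)\Big]\le C[w_s^2]^{1/2}.$$

Let $s_n\to\infty$. By (2.2) there are $s_n'\in[s_n,s_n+1]$ with $[w_s^2](s_n')\to0$, and $w(s_n)-w(s_n')\to0$ in $L^2_{\rm loc}$. Along a subsequence, $w(s'_n)$ converges to a constant $b$, weakly in $H^1_{\rm loc}$ and strongly in $H^1_{\rm loc}(\mathbb R^D\setminus\{0\})$. Passing to the limit in (2.1) gives $\alpha b=f(b)$, so $b\in\{0,\pm\kappa\}$. By continuity in $s$, the constant does not depend on the sequence. Thus $w(s)\to b$ in $L^2_{\rm loc}$.

**Step 2: profiles come from solitons.** Let $\phi\in C_c^\infty$ with $0\le\phi\le1$. Consider a nonzero profile of $v_n=\phi\,(w(s_n)-b)$, with parameters $(\mu_n,y_n)$. Since $v_n\to0$ in $L^2$ with fixed compact support, $\mu_n\to0$, and we may assume $y_n\to y_*$. Put
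$$w_n(\sigma,z)=\mu_n^aw(s_n+\mu_n^2\sigma,\,y_n+\mu_nz),\qquad 0\le\sigma\le1,\quad |z|<1/\mu_n .$$
On these balls, $\nabla w_n(\sigma)$ is bounded in $L^2$ and $w_n(\sigma)$ is bounded in $L^{p+1}$. The squared space-time $L^2$ norms of $\partial_\sigma w_n$ and $\Delta w_n+f(w_n)$ are at most
$$C\int_{s_n}^{s_n+\mu_n^2}\int_{B(y_n,1)}\big(w_s^2+|\Lambda w|^2\big)\longrightarrow0 .$$
Along a subsequence, $w_n$ therefore converges to a time-independent function $Q\in\dot H^1$ in $L^2_{\rm loc}$, and by interpolation in $L^p_{\rm loc}$. Hence $Q$ is a soliton, and the profile is $\phi(y_*)Q$.

Since $\mathcal N(\theta Q)\ge0$ for $0\le\theta\le1$, (2.5) gives
$$\liminf_n\mathcal N\big(\phi\,(w(s_n)-b)\big)\ge0 .\tag{4.1}$$

**Step 3: strong convergence away from the origin.** Along a subsequence, let $\mathfrak m$ and $\mathfrak n$ be the weak limits of the measures $|\nabla w(s_n)|^2dy$ and $|w(s_n)-b|^{p+1}dy$. By (4.1), $\int\phi^{p+1}d\mathfrak n\le\int\phi^2d\mathfrak m$. Letting $\phi$ decrease to the indicator of a compact set gives $\mathfrak n\le\mathfrak m$.

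Now let $\phi$ be supported away from $0$, and let $\mathcal E_\phi$ be $\mathcal E$ with $\rho$ replaced by $\phi\rho$. Then
$$\Big|\frac d{ds}\mathcal E_\phi\Big|=\big|[\phi w_s^2]+[w_s\nabla\phi\cdot\nabla w]\big|\le C\big([w_s^2]+[w_s^2]^{1/2}\big).$$
Hence $\mathcal E_\phi(w(s_n))=\mathcal E_\phi(w(s_n'))+o(1)\to\mathcal E_\phi(b)$. This says that $\frac12\mathfrak m=\frac1{p+1}\mathfrak n$ away from $0$. Since $\mathfrak n\le\mathfrak m$, both measures vanish there. So $w(s)\to b$ in $H^1_{\rm loc}(\mathbb R^D\setminus\{0\})$.

Let $v=\chi(w-b)$. The convergence just proved has two consequences. First, since the uniformly local bound controls the Gaussian tails,
$$\mathcal E(w)=\mathcal E(b)+\rho(0)E(v)+o(1).$$
Thus $E(v(s))$ converges. Second, testing (2.1) with $v$, which tends to $0$ in $L^q$ for $q<p+1$, gives
$$\mathcal N(v)=-\int w_sv+o(1).\tag{4.2}$$

**Step 4: the remainder vanishes.** By Steps 2 and 3, every nonzero profile of $v(s_n)$ is a soliton whose scale and centre tend to $0$. Sobolev's inequality gives $\|\nabla Q\|_2\ge c(D)$ for solitons, so there are finitely many of them. By (2.5), the remainder $r_n$ satisfies $\|\nabla r_n\|_2^2=\mathcal N(v(s_n))+o(1)$.

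It remains to show that $\mathcal N(v(s))\to0$. Aryan [2] uses the same two mechanisms below for bounded solutions.

*Case $D\ge5$.* Let $z=\chi(y/2)w_s$. Then $z_s=\chi(y/2)(\Delta-\frac12\Lambda+f'(w))w_s$ in the sense of distributions. The potential $f'(w)$ is bounded in $L^{D/2}(B(0,2))$, and $H^2\subset L^{2D/(D-4)}$. By duality, $\|z_s\|_{H^{-2}}\le C[w_s^2]^{1/2}$. Hence
$$\|z(s)\|_{H^{-1}}^2\le2\int_s^\infty\|z\|_2\|z_s\|_{H^{-2}}\longrightarrow0,$$
and (4.2) gives the claim.

*Case $D\in\{3,4\}$.* Here $E$ is a continuous polynomial on $\dot H^1$, and its Hessian is the identity minus a compact operator. By Lyapunov–Schmidt reduction, the critical points near a given soliton correspond, with the same values, to critical points of a real-analytic function of finitely many variables. By Łojasiewicz's inequality, such a function is locally constant on its critical set. Since $\dot H^1$ is separable, the numbers $\|Q\|_{p+1}^{p+1}=D\,E(Q)$ form a countable set.

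The limit points of the continuous function $\|v(s)\|_{p+1}^{p+1}$ form an interval. By (2.5), each is a finite sum of those numbers, so this function converges. As $E(v(s))$ converges, so does $\mathcal N(v(s))$. Its limit is $0$, by (4.2) along $s'_n$.

**Step 5: the radial case.** A nonzero profile has $|y_n|\le C\mu_n$. Otherwise rotations would produce arbitrarily many disjoint balls, each carrying a fixed amount of $\int|v|^{p+1}$. We may therefore take $y_n=0$ and profiles $\pm W$. Their number is $N=\lim E(v)/E(W)$.

Define continuous functions $\mu_j(s)$ by
$$\int_{|y|<\mu_j(s)}\big(|v(s)|^{p+1}+e^{-s}\big)\,dy=(j-\tfrac12)\int W^{p+1}.$$
The unit ball carries half of $\int W^{p+1}$. So along any resolving sequence, $\mu_j$ is asymptotic to the $j$-th scale. By the radial bound, $v(s,\mu_j(s))$ is nonzero for large $s$ and has the sign of the $j$-th bubble. By continuity this sign is constant. This proves (1.1). ∎

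## 5. Proof of Theorem 2(b)

Under (H), $w(s)$ is bounded in $L^{p+1}(\mathbb R^D)$, so $b=0$. Conversely, assume $b\equiv0$. Since $E(u(t))\le E(u_0)$, it suffices to bound $\|u(t)\|_{p+1}$. Let $\mathcal E_{t_0,x}(t)$ denote the energy $\mathcal E$ centred at $(t_0,x)$ and evaluated at time $t$.

**Step 1: a standard regularity criterion** (compare [7]). There is $\varepsilon_0=\varepsilon_0(D)>0$ with the following property. Let $2r^2\le t_*<T$ and $\Omega=[t_*-r^2,t_*]\times\bar B(x_*,r)$. If $\mathcal E_{t_0,x}(t_0-r^2)\le\varepsilon_0$ for all $(t_0,x)\in\Omega$, then $|u(t_*,x_*)|\le(2/r)^a$.

To prove this, put $d=r-\max(|x-x_*|,\sqrt{t_*-t})$, and let $(t_0,x)$ maximize $d\,|u|^{1/a}$ on $\Omega$. Suppose the maximum exceeds $2$. Then $\lambda=|u(t_0,x)|^{-1/a}<d(t_0,x)/2$, and maximality gives the hypothesis of (2.4). So $[w^2]\ge c(D)$ at time $t_0-c_*^2\lambda^2$, for the centre $(t_0,x)$. If $\varepsilon_0$ is small, this contradicts (2.2) and the monotonicity of $\mathcal E$.

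**Step 2: a pointwise bound near a given point.** Translate the point to $0$. Let $|x_*|$ be small, let $T-|x_*|^2\le t_*<T$, and put $r=\theta|x_*|$ with $\theta\le\frac14$. For $(t_0,x)\in\Omega$ and $t=t_0-r^2$, we have $\theta^2|x_*|^2\le T-t\le3|x_*|^2$ and
$$\mathcal E_{t_0,x}(t)\le C\int\big(|\nabla u|^2+r^{-2}u^2\big)(t,x')\,e^{-|x'-x|^2/4r^2}dx'.$$
By Theorem 1(b), we can fix $\theta$ so that the region $|x'-x|>|x_*|/2$ contributes at most $\varepsilon_0/2$. The rest tends to $0$ uniformly as $x_*\to0$, because $w\to0$ in $H^1_{\rm loc}(\mathbb R^D\setminus\{0\})$. Step 1 gives $r_0>0$ such that $|u(t,x)|\le C|x|^{-a}$ for $\sqrt{T-t}\le|x|\le r_0$.

By parabolic estimates, the functions $\ell^au(T+\ell^2t,\ell x)$ are then uniformly equicontinuous on $[-\frac19,0)\times\{\frac34\le|x|\le\frac32\}$ for small $\ell$. As $\ell\to0$ they tend to zero in $L^2$ at each fixed time, hence uniformly. So for each $\varepsilon>0$ there is $r_1>0$ with
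$$|u(t,x)|\le\varepsilon|x|^{-a}\qquad\text{for }3\sqrt{T-t}\le|x|\le r_1 .\tag{5.1}$$

**Step 3: a local integral bound.** Let $\phi=\chi(2x/r_1)$. For $t$ near $T$, both $u$ and $\nabla u$ are bounded on the support of $\nabla\phi$. Hence $\frac d{dt}E_{\phi^2}\le\int|\nabla\phi|^2|\nabla u|^2\le C$, and $E_{\phi^2}$ is bounded above. Theorem 1(b), (5.1) and Hardy's inequality give
$$\int\phi^2|u|^{p+1}\le C+\varepsilon^{p-1}\int\frac{\phi^2u^2}{|x|^2}\le C+C(D)\,\varepsilon^{p-1}\int\phi^2|\nabla u|^2 .$$
For small $\varepsilon$, these two bounds show that $\int\phi^2\mathbf e$ is bounded.

**Step 4: spatial infinity.** As $|x|\to\infty$, $\mathcal E_{t_0,x}(0)\to0$ uniformly for $t_0\in[T/4,T]$. By monotonicity and Step 1 with $r^2=T/8$, the solution is bounded on $[T/2,T)\times\{|x|\ge L\}$ for some $L$. With $\phi=1-\chi(x/2L)$,
$$\frac d{dt}\int\phi|u|^{p+1}\le\int|\Delta\phi|\,|u|^{p+1}+(p+1)\int\phi|u|^{2p}\le C+C\int\phi|u|^{p+1}.$$
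So $\int\phi|u|^{p+1}$ is bounded. Covering $\bar B(0,2L)$ by finitely many neighbourhoods from Step 3 completes the proof. ∎

## 6. Proof of Theorem 3

We use modulation analysis, in the tradition of [4, 11, 13]. Weighted sums of modulation parameters appear in [11]. The normalization $\mu^{-a}\Lambda W_\mu$, whose tail does not depend on $\mu$, is also used in [14].

### 6.1. Type II blow-up forces a bubble

Choose $t_n\to T$ such that $(T-t)^\alpha\|u(t)\|_\infty$ attains its maximum over $[T/2,t_n]$ at $t_n$, and these maxima tend to infinity. Choose $x_n$ with
$$\lambda_n^{-a}:=|u(t_n,x_n)|\ge2^{-a}\|u(t_n)\|_\infty .$$
Then $\lambda_n\ll\sqrt{T-t_n}$. By (2.4) and radial symmetry, $|u(t_n)|\ge\frac12\lambda_n^{-a}$ on the shell $\big||x|-|x_n|\big|<c_*\lambda_n$. Theorem 1(b) on $B(x_n,\sqrt{T-t_n})$ forces $|x_n|\le C\lambda_n$. Thus $|w|^{p+1}$ concentrates at the origin, and $N\ge1$.

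From now on assume $D\ne6$, that is, $a\neq2$. All estimates are for large $s$.

### 6.2. Setup

Write $r=|y|$ and $\langle h_1,h_2\rangle=\int_0^\infty h_1h_2\,r^{D-1}dr$, with norm $\|\cdot\|$. Set
$$\sigma=\min(1,a/2)<a,\qquad \bar p=\min(p,2),\qquad\text{so that}\quad a(\bar p-1)=2\sigma .$$
The function $v$ is supported in $r\le1$, satisfies $|v|\lesssim r^{-a}$, and tends to $0$ for each $r>0$. Also $\|\Lambda v\|\to0$, by Section 4. Since $\frac12\Lambda b=f(b)$, equation (2.1) gives
$$v_s=\mathcal T-\tfrac12\Lambda v+F+F_1,\qquad \mathcal T=\Delta v+f(v),\qquad F=f(b+v)-f(b)-f(v).\tag{6.1}$$
The cutoff error $F_1$ is supported in $\frac12\le r\le1$, and $\|F_1\|\to0$. Since $|F|\lesssim r^{-2}1_{r\le1}$ and $\sigma<a$, dominated convergence gives $\|r^{1-\sigma}F\|\to0$. Therefore
$$X:=\|r^{1-\sigma}\mathcal T\|\le C[w_s^2]^{1/2}+o(1).\tag{6.2}$$

Put $\xi=\log r$, $\varphi=r^av$ and $U=r^aW$. Then $U$ is a positive multiple of $(\cosh\xi)^{-a}$, and $U''-a^2U+U^p=0$. Below, $\|\cdot\|_q$ is the norm of $L^q(\mathbb R,d\xi)$. We have
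$$\mathcal R:=r^{a+2}\mathcal T=\varphi''-a^2\varphi+f(\varphi),\qquad X=\|e^{-\sigma\xi}\mathcal R\|_2 .$$

**Choice of scales.** Let $Y=(\Lambda+a)\Lambda W$ and $Z=r^{a+2}Y$. A direct computation gives
$$Z=-aU(1+\tanh\xi)\big(1+(a+1)\tanh\xi\big),\qquad \int ZU'=a^2(a+2)\int U^2\tanh^2\xi>0 .$$
By (1.1), the function $z\mapsto\iota_j\int\varphi\,Z(\cdot-\log\mu_j-z)$ converges in $C^1_{\rm loc}$ to $z\mapsto\int U(\cdot+z)Z$. By the implicit function theorem we may therefore change each $\mu_j$ by a factor $1+o(1)$ so that it is $C^1$ and
$$\iota_j\int\varphi Z_j=\int UZ,\qquad\text{equivalently}\qquad \iota_j\langle v,Y_{\mu_j}\rangle=\mu_j^2\langle W,Y\rangle .\tag{6.3}$$
Here $\xi_j=\log\mu_j$ and $Z_j=Z(\cdot-\xi_j)$. Similarly put $U_j=U(\cdot-\xi_j)$ and $W_j=W_{\mu_j}$. Define
$$H_j=\iota_j\mu_j^{-a}\langle v,\Lambda W_j\rangle+\frac{\langle W,Y\rangle}{2-a}\,\mu_j^{2-a}.$$
Since $\partial_\mu(\mu^{-a}\Lambda W_\mu)=-\mu^{-a-1}Y_\mu$, condition (6.3) cancels the terms containing $d\mu_j/ds$. Thus
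$$\frac{dH_j}{ds}=\iota_j\mu_j^{-a}\langle v_s,\Lambda W_j\rangle .\tag{6.4}$$

**Interactions.** Let $\mu=\mu_N$ and $q_j=(\mu_j/\mu_{j+1})^a$ for $1\le j<N$. Put $q_0=q_N=0$ and $q=\sum q_j$. Define
$$S_j=\sum_{k\ne j}U_k,\qquad \Pi=\sum_{j<k}U_jU_k,\qquad m(\xi)=\min\big(1,e^{-\sigma(\xi-\xi_N)}\big).$$
Fix $\theta\in(\frac12,\frac{\bar p}2)$. We have $\Pi\lesssim\min(q,\sum U_j)$ everywhere, and $\Pi\lesssim qe^{-2a(\xi-\xi_N)}$ for $\xi\ge\xi_N$. Hence
$$\|\Pi\|_1+\|m^{-1}\Pi^{\bar p/2}\|_2\lesssim q^\theta,\qquad \int\Pi^{(\bar p+1)/2}=o(q).\tag{6.5}$$

The remainder $\gamma=\varphi-\sum\iota_jU_j$ tends to $0$ in $H^1(\mathbb R)$ and satisfies
$$\gamma''-a^2\gamma+V\gamma=\mathcal R-I,\tag{6.6}$$
where
$$V=\int_0^1f'\Big(\sum\iota_jU_j+\tau\gamma\Big)d\tau,\qquad I=f\Big(\sum\iota_jU_j\Big)-\sum\iota_jU_j^p .$$
Note that $V=p\sum U_j^{p-1}+o(1)$ uniformly. Where $U_k$ is the largest of the $U_j$,
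$$|I|\lesssim U_k^{\bar p-1}S_k\lesssim\Pi^{\bar p/2}.\tag{6.7}$$

### 6.3. Two estimates

**Lemma 6.** *With $\beta=\mu^\sigma X+q^\theta$, we have $\|m\gamma\|_\infty+\|m\gamma\|_2\lesssim\beta$.*

*Proof.* By (6.3), (6.5) and (6.7),
$$\|m(\mathcal R-I)\|_2\lesssim\beta,\qquad \Big|\int\gamma Z_j\Big|\lesssim\|\Pi\|_1\lesssim\beta .$$
Suppose $\|m\gamma\|_\infty>n\beta$ along a sequence $s_n\to\infty$. Let $\xi^*_n$ maximize $m|\gamma|$, and put $\gamma_n=\gamma(\xi_n^*+\cdot)/\gamma(\xi_n^*)$. Then $\gamma_n(0)=1$ and $|\gamma_n|\le e^{\sigma|\xi|}$. The correspondingly normalized right side of (6.6) tends to $0$ in $L^2_{\rm loc}$. So a subsequence converges locally uniformly to some $\gamma_\infty\ne0$.

If $|\xi_n^*-\xi_j|\to\infty$ for every $j$, then $\gamma_\infty''=a^2\gamma_\infty$. This is impossible because $\sigma<a$.

Otherwise, after a translation, $\gamma_\infty''-a^2\gamma_\infty+pU^{p-1}\gamma_\infty=0$. Every solution not proportional to $U'$ grows like $e^{a|\xi|}$, so $\gamma_\infty$ is a multiple of $U'$. Dominated convergence gives $\int\gamma_\infty Z=0$, which contradicts $\int ZU'>0$. Thus $\|m\gamma\|_\infty\lesssim\beta$.

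Finally, $\gamma=\frac1{2a}e^{-a|\cdot|}*(V\gamma+I-\mathcal R)$, and this convolution is bounded on $L^2(m^2d\xi)$. Hence $\|m\gamma\|_2\lesssim\|m\gamma\|_\infty+o(1)\|m\gamma\|_2+\beta$. ∎

**Lemma 7.** *With $\varsigma_j=\iota_j\iota_{j+1}$ and a constant $c_1=c_1(D)>0$,*
$$\iota_j\langle\mathcal T,\Lambda W_j\rangle=c_1(\varsigma_{j-1}q_{j-1}-\varsigma_jq_j)+o(q)+O(\mu^{2\sigma}X^2).\tag{6.8}$$

*Proof.* Testing (6.6) with $U_j'$ gives
$$\langle\mathcal T,\Lambda W_j\rangle=\int\mathcal RU_j'=\int IU_j'+\int(V-pU_j^{p-1})\gamma U_j' .$$
For bounded $z$ we have $|f'(U_j+z)-f'(U_j)|\lesssim\min(U_j^{\bar p-2}|z|,|z|^{\bar p-1})$. The right side is increasing and subadditive in $|z|$. Since $|U_j'|\le aU_j$, we get
$$|(V-pU_j^{p-1})U_j'|\lesssim U_j^{\bar p-1}|\gamma|+(U_jS_j)^{\bar p/2}\lesssim m^2|\gamma|+\Pi^{\bar p/2}.$$
By Lemma 6 and (6.5), the last integral is $O(\beta^2)=O(\mu^{2\sigma}X^2)+o(q)$.

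Where $U_k$ is the largest bubble,
$$\Big|I-pU_j^{p-1}\sum_{i\ne j}\iota_iU_i\Big|\,U_j\lesssim U_kS_k^{\bar p}\lesssim\Pi^{(\bar p+1)/2}.$$
For $k=j$ this follows from Taylor's formula. For $k\ne j$ it follows from (6.7) and $U_j\le S_k\lesssim U_k$. By (6.5) and integration by parts,
$$\int IU_j'=-\sum_{i\ne j}\iota_i\int U_j^pU_i'+o(q).$$
Dominated convergence gives $\int U^pU'(\cdot-d)=\pm(c_1+o(1))e^{-a|d|}$ as $d\to\pm\infty$, with $c_1>0$. Non-neighbouring bubbles contribute $O(q^2)$, and (6.8) follows. ∎

### 6.4. The case $D\ge7$ is impossible

Here $a>2$ and $\sigma=1$. The functions $\Lambda W$ and $\Lambda^2W$ belong to $L^{(p+1)/p}$, and the adjoint of $\Lambda$ is $-\Lambda-2$. In particular,
$$\langle W,Y\rangle=(a-2)\langle W,\Lambda W\rangle-\|\Lambda W\|^2 .$$
Since $\mu_j^av(\mu_j\,\cdot)\rightharpoonup\iota_jW$ in $L^{p+1}$, we obtain, with $c_0=\|\Lambda W\|^2/(a-2)$,
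$$H_j=(c_0+o(1))\mu_j^{2-a},\qquad \iota_j\langle\Lambda v,\Lambda W_j\rangle=(\|\Lambda W\|^2+o(1))\mu_j^2 .$$
The background is negligible, because
$$|\langle F+F_1,\Lambda W_j\rangle|\lesssim\mu_j^a|\log\mu_j|=o(\mu_j^2).$$

Put $\zeta_j=(H_j/c_0)^{2/(2-a)}=(1+o(1))\mu_j^2$. By (6.1), (6.4) and (6.8),
$$\frac{d\zeta_j}{ds}=-\frac{2+o(1)}{\|\Lambda W\|^2}\,\iota_j\langle v_s,\Lambda W_j\rangle=(1+o(1))\zeta_j+c_2(\varsigma_jq_j-\varsigma_{j-1}q_{j-1})+o(q)+O(\mu^2X^2),$$
where $c_2>0$.

Define $n_1=N$ and $n_{j+1}=n_j-\varsigma_j$, so that every $n_j\ge1$. Then $\zeta=\sum n_j\zeta_j$ is comparable to $\mu^2$. The interaction terms add up to $(c_2+o(1))q\ge0$. Using (6.2), we conclude that
$$\frac{d\zeta}{ds}\ge\big(\tfrac12-C[w_s^2]\big)\zeta .$$
Since $\int[w_s^2]\,ds<\infty$, this forces $\zeta\to\infty$, contradicting $\mu\to0$.

### 6.5. If $D\le5$, then $b=0$

Here $a<2$, $p>2$ and $2\sigma=a$. For $j<N$,
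$$|\langle\mathcal T,\Lambda W_j\rangle|\le X\|e^{\sigma\xi}U_j'\|_2\lesssim\mu_j^\sigma X\le q^{1/2}\mu^\sigma X .$$
Summing (6.8) over $j\le k$, for each $k<N$, gives $q\lesssim q^{1/2}\mu^\sigma X+\mu^aX^2$. Hence $q\lesssim\mu^aX^2$, and therefore
$$\beta\lesssim\mu^\sigma X,\qquad \mu^{-a}\langle\mathcal T,\Lambda W_N\rangle=O(X^2).\tag{6.9}$$

On $r\le1$ we have
$$\mu^{-a}\big(|\Lambda W_N|+|\Lambda^2W_N|\big)\lesssim r^{2-D},\qquad |v|\lesssim r^{-a},\qquad |F-bf'(v)|\lesssim r^{a-2}.$$
Both $v$ and $F-bf'(v)$ vanish for $r>1$ and tend to $0$ pointwise. After moving $\Lambda$ off $v$, dominated convergence gives
$$H_N\to0,\qquad \mu^{-a}\big\langle-\tfrac12\Lambda v+F-bf'(v)+F_1,\ \Lambda W_N\big\rangle\to0 .\tag{6.10}$$

It remains to evaluate
$$\mu^{-a}\langle f'(v),\Lambda W_N\rangle=\int_{-\infty}^0f'(\varphi)\,U_N'\,e^{a(\xi-\xi_N)}d\xi .$$
The factor $|U_N'|e^{a(\xi-\xi_N)}$ is at most $C\min(1,e^{2a(\xi-\xi_N)})$. On $\xi<\xi_N$, dominated convergence lets us replace $f'(\varphi)$ by $f'(U_N)$ with error $o(1)$. On $(\xi_N,0)$, Lemma 6 and (6.9) bound the error of the same replacement by
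$$C\int_{\xi_N}^0(S_N+|\gamma|)\lesssim q+\beta\mu^{-\sigma}\lesssim o(1)+X .$$
The integral therefore equals $c_3+o(1)+O(X)$, where
$$c_3=\int(U^p)'e^{a\xi}=-a\int U^pe^{a\xi}\ne0 .$$
Together with (6.1), (6.4), (6.9) and (6.10), this gives
$$\frac{dH_N}{ds}=\iota_Nc_3\,b+o(1)+O(X+X^2).$$
Integrate over $[s,s+1]$ and let $s\to\infty$. Since $H_N\to0$ and $\int_s^{s+1}X^2\to0$, we obtain $b=0$. This completes the proof of Theorem 3. ∎
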